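\documentclass{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\EE}{\mathcal E}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\bw}{\mathbf w}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\hdim}{\dim_{\mathrm H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Weighted Dirichlet non-improvable sets]{The Hausdorff dimension of weighted Dirichlet non-improvable sets and integer points near curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real number is Dirichlet non-improvable at a given rate when the products of its consecutive partial quotients are large infinitely often. We study the corresponding sets of vectors and of linear forms in $\R^m$, for arbitrary weights $w_1,\dots,w_m$, boxes of arbitrary shape $c_1,\dots,c_m$, and approximating functions $\psi(t)=(1-t^{-\tau+o(1)})/t$. We prove that, for all but countably many $\tau>0$, their Hausdorff dimension is an explicit increasing function of the growth exponent of the number of integer points near the curve
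\[
u\mapsto(c_1u^{w_1},\dots,c_mu^{w_m}).
\]
The metric problem is therefore equivalent to an arithmetic one. For all weights and almost all boxes we obtain a closed formula up to an explicit critical value of $\tau$. Beyond that value the sets are empty, so Dirichlet's theorem can be improved for every vector. For a rectangle in the plane the dimension is governed by the irrationality exponent of the ratio of its sides.
\end{abstract}

\maketitle

\section{Introduction}

Let $a_1(x),a_2(x),\dots$ be the partial quotients of an irrational number $x\in(0,1)$, and let $q_n(x)$ be the denominators of its convergents. A large partial quotient produces an unusually good rational approximation. Kleinbock and Wadleigh \cite{KW} found that a large product $a_na_{n+1}$ produces a moment at which Dirichlet's theorem is almost sharp. Throughout, $\psi$ is a positive continuous function, defined for large $t$, such that
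\[
F(t):=1-t\psi(t)>0,
\]
and $\|\cdot\|$ is the distance to the nearest integer. The number $x$ is called $\psi$-Dirichlet non-improvable if the system $\|qx\|<\psi(t)$, $0<q<t$ has no integer solution for an unbounded set of $t$. For monotonic $\psi$, and up to constant factors, this means that $a_na_{n+1}$ exceeds $1/F(q_n)$ infinitely often. When
\begin{equation}\label{tau}
\lim_{t\to\infty}\frac{-\log F(t)}{\log t}=\tau\in(0,\infty),
\end{equation}
such numbers form a null set whose Hausdorff dimension is known.

\begin{theorem}[{\cite[Hussain--Kleinbock--Wadleigh--Wang]{HKWW}}]\label{HKWWthm}
If $\psi$ is non-increasing and satisfies \eqref{tau}, then the set of $\psi$-Dirichlet non-improvable numbers has Hausdorff dimension $2/(2+\tau)$.
\end{theorem}

There is now a detailed dimension theory for the growth of $a_n$ and of $a_na_{n+1}$; see \cite{WW,HWX,BBH}. Hussain, Li and Shulga \cite{HLS} prescribed the two rates of growth independently. They showed in particular that, as the rates vary, the resulting set can pass directly from positive dimension to being empty.

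All these results rest on continued fractions, but the underlying question makes sense in every dimension. Fix $m\ge1$, \emph{weights} $\bw$ and a \emph{shape} $\bc$:
\[
0<w_1\le\dots\le w_m,\quad \sum_i w_i=1,\qquad c_1,\dots,c_m>0,\quad\prod_ic_i=1.
\]
For $x\in\T^m=\R^m/\Z^m$ consider the two systems
\begin{align}
\|qx_i\|&<c_i^{-1}\psi(t)^{w_i}\quad(1\le i\le m),&&0<q<t,\quad q\in\Z,\label{S}\\
\|k\cdot x\|&<\psi(t),&&|k_i|<c_it^{w_i}\quad(1\le i\le m),\quad k\in\Z^m\setminus\{0\}.\label{L}
\end{align}
Let $\EE(\psi)$ be the set of $x$ for which \eqref{S} has no solution for an unbounded set of $t$. Define $\EE^*(\psi)$ in the same way from \eqref{L}. The Lebesgue theory of these sets, and of their analogues for matrices, was developed by Kleinbock, Str\"ombergsson and Yu \cite{KSY} and completed by Str\"ombergsson and Yu.

\begin{theorem}[{\cite[Str\"ombergsson--Yu]{SY}}]
Let $\bc=(1,\dots,1)$, and let $\psi$ and $F$ be non-increasing. Then $\EE(\psi)$ and $\EE^*(\psi)$ have zero or full Lebesgue measure according as
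\[
\sum_n\frac1n\,F(n)^{(m^2+3m-2)/2}\,\log^{m(m+1)/2}\Big(1+\frac1{F(n)}\Big)
\]
converges or diverges.
\end{theorem}

The Hausdorff theory of the inhomogeneous problem is also known, with or without weights \cite{KK,He}. For the homogeneous sets above we know of no published dimension formula when $m\ge2$.

The Lebesgue criterion does not involve the weights, and the dimension of weighted well approximable vectors depends on them continuously \cite{Rynne}. One might expect the same of $\hdim\EE(\psi)$. We show instead that it depends on the arithmetic of $\bw$ and $\bc$, and we identify the dependence.

\subsection{Main results}
For $\sigma>0$ and $T>1$ let
\[
\RR_\sigma(T)=\Big\{(P_1,\dots,P_m)\in\N^m:\ \max_i\Big|\frac{P_i}{c_iu^{w_i}}-1\Big|\le T^{-\sigma}\text{ for some }u\in[T,2T]\Big\},
\]
and put
\[
h(\sigma)=\limsup_{T\to\infty}\frac{\log\#\RR_\sigma(T)}{\log T}\in\{-\infty\}\cup[0,1].
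\]
The function $h$ is non-increasing, and we write $h(\tau\pm)$ for its one-sided limits. With $y_+=\max\{y,0\}$, define
\[
\nu(\sigma,h)=h+\sum_{i=1}^m\big(iw_i+(m-i)(w_i-\sigma)_+\big),\qquad
D(\sigma,h)=\min_{1\le j\le m}\frac{\nu(\sigma,h)+\sum_{i<j}(w_j-w_i)}{1+\sigma+w_j}.
\]
We use the convention $\hdim\emptyset=-\infty$. \emph{Every statement below about $\EE(\psi)$ holds for $\EE^*(\psi)$ as well.}

\begin{theorem}\label{main}
Let $m$, $\bw$ and $\bc$ be arbitrary, and let $\psi$ satisfy \eqref{tau}. Then
\[
D(\tau,h(\tau+))\le\hdim\EE(\psi)\le D(\tau,h(\tau-)).
\]
In particular, unless $\tau$ is one of the at most countably many discontinuities of $h$,
\[
\hdim\EE(\psi)=D(\tau,h(\tau)),
\]
and $\EE(\psi)$ is empty if $h(\tau)=-\infty$ and has positive dimension otherwise.
\end{theorem}

No monotonicity of $\psi$ is needed. For $m=1$ we have $h\equiv1$, and the formula is that of Theorem~\ref{HKWWthm}. For $m\ge2$ the next result evaluates it in the typical case. Put
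\[
\tau^*=\min_{2\le j\le m}\frac{w_1+\dots+w_j}{j-1}.
\]

\begin{theorem}\label{typical}
Let $m\ge2$, and let $\psi$ satisfy \eqref{tau}.
\begin{itemize}
\item[\rm(i)] For all $\bw$ and $\bc$, if $\tau<w_2$ then $\hdim\EE(\psi)=D\big(\tau,1-(m-1)\tau\big)$.
\item[\rm(ii)] For every $\bw$ and almost every $\bc$, the same formula holds whenever $\tau<\tau^*$, and $\EE(\psi)=\emptyset$ whenever $\tau>\tau^*$.
\item[\rm(iii)] For every $\bc$ and almost every $\bw$, we have $\EE(\psi)=\emptyset$ whenever $\tau>\tau^*$.
\end{itemize}
The exceptional null sets do not depend on $\psi$.
\end{theorem}

Special parameters behave differently, as the following two propositions show.

\begin{proposition}\label{rational}
Let $\bc=(1,\dots,1)$ and $w_i=a_i/b$, where $a_1,\dots,a_m$ are positive integers with greatest common divisor $1$. Let $\psi$ satisfy \eqref{tau}. If $\tau>a_1a_m/b$, then
\[
\hdim\EE(\psi)=D(\tau,1/b).
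\]
If $a_1=1$, then $\hdim\EE(\psi)=D\big(\tau,w_1+\sum_{i\ge2}(w_i-\tau)_+\big)$ for every $\tau$.
\end{proposition}

For example, when $m=2$, $\bc=(1,1)$ and $\tau>1$, the set $\EE(\psi)$ is empty for almost all weights, but has dimension $6/(4+3\tau)$ for the weights $(1/3,2/3)$.

\begin{proposition}\label{rectangle}
Let $m=2$ and $\bw=(1/2,1/2)$. Let $\omega\in[2,\infty]$ be the irrationality exponent of $c_2/c_1$, with $\omega=\infty$ if this ratio is rational. If $\psi$ satisfies \eqref{tau}, then
\[
\hdim\EE(\psi)=\begin{cases}
\dfrac{6-4\tau}{3+2\tau}&\text{if }\tau\le1/2,\\[2ex]
\dfrac{\max\{5-2\tau,\ 4-2\tau/\omega\}}{3+2\tau}&\text{if }1/2\le\tau<\omega/2,
\end{cases}
\]
and $\EE(\psi)=\emptyset$ if $\tau>\omega/2$.
\end{proposition}

The discontinuities of $h$ have to be excluded in Theorem~\ref{main}, because there $\tau$ need not determine the answer.

\begin{proposition}\label{boundary}
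Let $m=2$, $\bw=(1/2,1/2)$, and let $c_2/c_1$ be badly approximable. Put
\[
\psi_1(t)=\frac1t-\frac1{t^2\log t},\qquad\psi_2(t)=\frac1t-\frac{\log t}{t^2}.
\]
Then $\tau=1$ for both functions, but $\EE(\psi_1)=\emptyset$ and $\hdim\EE(\psi_2)=3/5$.
\end{proposition}

We do not compute $h$ for all parameters, and we do not treat matrices with at least two rows and two columns. Since $D$ is strictly increasing in $h$, any evaluation of the dimension is an evaluation of $h$, which can be a hard problem. For $\bw=(2/5,3/5)$ and $\bc=(1,1)$, for instance, it amounts to counting the solutions of
\[
|P_1^3-P_2^2|\ll T^{6/5-\sigma},\qquad P_1\asymp T^{2/5}.
\]
This is the inequality of Hall's conjecture; see \cite{Elkies}.

Theorem~\ref{main} is deduced from the following one-sided estimates.

\begin{theorem}\label{onesided}
Let $\sigma>0$.
\begin{itemize}
\item[\rm(i)] If $t^\sigma F(t)\to0$, then $\hdim\EE(\psi)\le D(\sigma,h(\sigma))$.
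\item[\rm(ii)] If $F(t)\to0$ and $t^\sigma F(t)\to\infty$, then $\hdim\EE(\psi)\ge D(\sigma,h(\sigma))$.
\end{itemize}
\end{theorem}

In the upper bound, the product of two consecutive partial quotients is replaced by the products of the entries of a basis matrix along cycles. In the lower bound, we distribute mass over random generators of finite cyclic groups and then apply a random integer shear. This requires no information on the points of $\RR_\sigma(T)$ except their number.

The paper is organised as follows. Section~\ref{prelim} contains the auxiliary results. In Section~\ref{dimension} we prove Theorems~\ref{onesided} and~\ref{main}. Theorem~\ref{typical} is proved in Section~\ref{typicalsec}, and the three propositions in Section~\ref{props}.

\section{Preliminaries and auxiliary results}\label{prelim}

We write $|\cdot|$ for the supremum norm, $e(y)=e^{2\pi iy}$, and $\varphi$ for Euler's function. Implied constants may depend on the fixed parameters $m,\bw,\bc,\sigma$. The notation $X\lessapprox X'$ means $X\le T^{o(1)}X'$ as $T\to\infty$, uniformly in all other variables. Given $\sigma$ and a large $T$, we put
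\[
\eps=T^{-\sigma},\qquad Y_i=T^{w_i},\qquad |x|_Y=\max_iY_i|x_i|.
\]

\subsection{Hausdorff dimension and energy}
For a measure $\mu$ on $\T^m$ let $I_s(\mu)=\iint\operatorname{dist}(x,x')^{-s}\,d\mu(x)\,d\mu(x')$. A compact set carrying a non-zero measure with $I_s(\mu)<\infty$ has dimension at least $s$ \cite{FalconerBook}. We identify a function $f$ with the measure $f\,dx$. The next lemma is a simple case of results of Persson and Reeve \cite{PR} and Persson \cite{Persson}.

\begin{lemma}\label{energy}
Let $0<s<m$. Let $f_j\ge0$ be continuous functions on $\T^m$ which converge weakly to Lebesgue measure and satisfy $\sup_jI_s(f_j)<\infty$. Then $\hdim\limsup_j(\supp f_j)\ge s$.
\end{lemma}

\begin{proof}
Let $0<s'<s$ and let $g\ge0$ be continuous. Then $gf_j\to g$ weakly. Pairs at distance less than $r$ contribute $O_g(r^{s-s'})$ to $I_{s'}(gf_j)$, uniformly in $j$. Hence $I_{s'}(gf_j)\to I_{s'}(g)$. Starting from $g_0=1$, choose $j_1<j_2<\cdots$ so that the mass and the $s'$-energy of $g_l=g_{l-1}f_{j_l}$ are within $4^{-l}$ of those of $g_{l-1}$. A weak limit point of the $g_l$ is a non-zero measure of finite $s'$-energy on $\bigcap_l\supp f_{j_l}$.
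\end{proof}

\subsection{Almost critical lattices}
Call a lattice in $\R^d$ \emph{admissible} if it has no non-zero point in $(-1,1)^d$. We use Haj\'os's theorem in the following form (see also \cite[Theorem 2.3]{KSY}).

\begin{theorem}[{\cite[Haj\'os]{Hajos}}]\label{hajos}
After a permutation of the coordinates, an admissible lattice of covolume $1$ has a triangular basis matrix whose diagonal entries equal $1$.
\end{theorem}

We regard a matrix $G=(g_{ab})$ as a directed graph in which the edge $a\to b$, for $a\ne b$, has weight $|g_{ab}|$. The weight of a walk is the product of the weights of its edges. Quantitative versions of Theorem~\ref{hajos} appear in \cite{KSY} and, in terms of the overlap of cubes, in \cite{Frijio}. We need to control cycles of every length, and we give a proof of the form that we use. It starts from the classical Fourier criterion for tiling by cubes; see \cite{Kol}.

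\begin{lemma}\label{stab}
For each $d\ge2$ there are $A,\delta_0>0$ with the following property. Let $\Lambda\subset\R^d$ be admissible with covolume $(1-\delta)^{-1}$, where $0<\delta\le\delta_0$. Then $\Lambda$, and likewise its dual $\Lambda^*$, is generated by the rows of a matrix $G$ such that
\[
|g_{ab}|\le A,\qquad|g_{aa}-1|\le A\delta,\qquad\text{every cycle has weight at most }A\delta.
\]
In particular, all principal minors of $G$ equal $1+O(\delta)$.
\end{lemma}

\begin{proof}
The statement about minors follows by expanding them. Suppose that $G$ has the three properties. By Cramer's rule, the diagonal entries of $G^{-1}$ are $1+O(\delta)$. Moreover, for $a\ne b$ the $(a,b)$ entry of $G^{-1}$ is bounded by a constant times the largest weight of a path from $a$ to $b$ in $G$. So the transpose of $G^{-1}$ has the three properties too, with a larger $A$. It is therefore enough to treat $\Lambda^*$.

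Suppose that the assertion fails. Take a sequence of lattices with $\delta\to0$ such that no value of $A$ works for infinitely many of them. Limits below are taken along this sequence, and we pass to subsequences freely.

\smallskip
\emph{Step 1: a Fourier inequality.} The open unit cube embeds in $\R^d/\Lambda$, and its complement has volume $\delta/(1-\delta)$. A non-trivial character has integral zero. Hence, with $S(y)=\sin(\pi y)/(\pi y)$,
\begin{equation}\label{fourier}
\prod_b|S(\xi_b)|\le2\delta\qquad\text{for all }\xi\in\Lambda^*\setminus\{0\}.
\end{equation}
By Mahler's compactness criterion, $\Lambda$ converges to an admissible lattice of covolume $1$. By Theorem~\ref{hajos}, after permuting the coordinates, $\Lambda^*$ is generated by the rows of a matrix $G$ which tends to a fixed upper unipotent matrix $U=(u_{ab})$. Integer row operations let us assume that $|u_{ab}|\le1/2$ for $a\ne b$. Then all edges of $G$ have weight at most $3/4$, and \eqref{fourier} applied to row $a$ gives $g_{aa}=1+O(\delta)$. So the largest weight $\kappa$ of a cycle satisfies $\kappa/\delta\to\infty$. We may assume that it is always attained on the same cycle. Every closed walk has weight at most $\kappa$.

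\smallskip
\emph{Step 2: the heaviest cycle.} Call an edge $a\to b$ \emph{heavy} if $u_{ab}\ne0$, and \emph{light} otherwise. Heavy edges increase the index, so the cycle has $r\ge1$ light edges. Write them in cyclic order as $b_j\to a_{j+1}$, $j\in\Z/r\Z$, and let $e_j$ be their weights. Then
\[
e_j\to0,\qquad\kappa\asymp\prod_je_j,\qquad\delta=o(e_j).
\]
Let $R_j$ consist of $a_j$ and of all vertices that can be reached from it by heavy edges. Thus $b_j\in R_j$. Put $R=\bigcup_jR_j$.

Let $b\in R_i$ and $b\ne a_{j+1}$. Follow the cycle from $a_{j+1}$ to $a_i$, then heavy edges to $b$, and then the edge $b\to a_{j+1}$. This closed walk has weight at most $\kappa$. Therefore $|g_{ba_{j+1}}|\ll e_j$ if $i=j$, and $|g_{ba_{j+1}}|\ll e_ie_j$ if $i\ne j$. We may thus define
\[
\ell_j(b)=\lim g_{ba_{j+1}}/e_j\quad(b\in R\setminus\{a_{j+1}\}),\qquad\ell_j(a_{j+1})=0.
\]
The function $\ell_j$ is supported on $R_j'=R_j\setminus\bigcup_{i\ne j}R_i$, and $\ell_j(b_j)\ne0$. The sets $R_j'$ are disjoint. A heavy edge which starts in $R$ and ends in $R_j'$ must start in $R_j'$. In particular $a_j\in R_j'$.

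\smallskip
\emph{Step 3: a test vector.} We claim that there is a row vector $n\in\Z^d$, supported on $R$, such that
\begin{itemize}
\item[(a)] $(nU)_b\notin\Z\setminus\{0\}$ for every $b\in R\setminus\{a_1,\dots,a_r\}$;
\item[(b)] $\sum_b\ell_j(b)n_b\ne0$ for every $j$.
\end{itemize}
Write $(nU)_b=n_b+s_b$, where $s_b=\sum_{c<b}n_cu_{cb}$. If $s_b\in\Z$, condition (a) at $b$ is met by $n_b=-s_b$. If $s_b\notin\Z$, it is met by every $n_b$. So when the coordinates are chosen in increasing order, a partial choice satisfying (a) can always be continued. For $b\in R_j'$ the number $s_b$ involves only coordinates in $R_j'$. Hence we may treat each $R_j'$ separately and fill in the rest of $R$ afterwards.

Say that $b\in R_j'$ \emph{can be freed} if the earlier coordinates in $R_j'$ can be chosen, subject to (a), so that every value of $n_b$ is allowed. The vertex $a_j$ can be freed. For any other $b\in R_j'$, let $c\in R_j'$ be the largest vertex with a heavy edge to $b$. By induction $c$ can be freed. Since $u_{cb}\notin\Z$, one of the choices $n_c=0,1$ gives $s_b\notin\Z$. So $b$ can be freed. Now free the largest $b$ with $\ell_j(b)\ne0$, and choose $n_b$ to satisfy (b). This proves the claim.

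\smallskip
\emph{Step 4: the contradiction.} The vector $\xi=nG$ is a non-zero element of $\Lambda^*$. If $b\notin R$, then $\xi_b\to(nU)_b=0$. Together with (a), this gives $|S(\xi_b)|\gg1$ for all $b\notin\{a_1,\dots,a_r\}$. Moreover,
\[
\xi_{a_{j+1}}=n_{a_{j+1}}+\Big(\sum_b\ell_j(b)n_b+o(1)\Big)e_j,
\]
so $|S(\xi_{a_{j+1}})|\gg e_j$ by (b). Then \eqref{fourier} gives $\kappa\ll\delta$, a contradiction.
\end{proof}

\subsection{Rational points and integer points}
For a non-singular integer $m\times m$ matrix $C$ put
\[
\Gamma(C)=C^{-1}\Z^m/\Z^m\subset\T^m.
\]
This is a group of order $|\det C|$. We write $\Z^mC$ for the lattice generated by the rows of $C$.

\begin{lemma}\label{generator}
Suppose that $\Gamma(C)$ is cyclic, and let $y$ be a uniformly random generator. For $k\in\Z^m$ let $n$ be the least positive integer with $nk\in\Z^mC$. Then $|\mathbb E\,e(k\cdot y)|\le1/\varphi(n)$. If $n\ge2$, then also $\mathbb P(\|k\cdot y\|\le\eta)\le2\eta n/\varphi(n)$ for every $\eta>0$.
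\end{lemma}

\begin{proof}
The character $y\mapsto e(k\cdot y)$ of $\Gamma(C)$ has order $n$. So $k\cdot y$ is uniformly distributed, modulo $1$, over the reduced fractions with denominator $n$. The sum of the primitive $n$th roots of unity is $0$ or $\pm1$. For $n\ge2$, at most $2\eta n$ of these fractions lie within $\eta$ of $0$.
\end{proof}

Let $\mathcal P_\sigma(T)$ be the set of first coordinates of the points of $\RR_\sigma(T)$. The value of $P_1$ determines $u$ up to a factor $1+O(\eps)$, and so confines each $P_i$ to an interval of length $O(\eps Y_i)$. Conversely, fix a point of $\RR_\sigma(T)$ and a corresponding $u$. Each $P_i$ can then be replaced by any integer in an interval of length $\asymp\eps Y_i$ which contains it. Hence
\begin{equation}\label{fibre}
\#\RR_\sigma(T)\asymp\#\mathcal P_\sigma(T)\prod_{i\ge2}(1+\eps Y_i).
\end{equation}

\section{Hausdorff dimension of $\EE(\psi)$}\label{dimension}

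We prove the two parts of Theorem~\ref{onesided} in turn, for both systems at once. Write $\nu=\nu(\sigma,h(\sigma))$.

\subsection{Upper bound}
Assume that $t^\sigma F(t)\to0$. For $x\in\R^m$ consider the lattice
\begin{equation}\label{lattice}
\Big\{\Big(v(k_0+k\cdot x),\ \frac{k_1}{c_1u^{w_1}},\dots,\frac{k_m}{c_mu^{w_m}}\Big):\ (k_0,k)\in\Z^{m+1}\Big\},
\end{equation}
with coordinates numbered $0,\dots,m$. Let $t$ be large. If \eqref{L} has no solution, then \eqref{lattice} with $(u,v)=(t,1/\psi(t))$ is admissible. If \eqref{S} has no solution, then the lattice of vectors
\[
\big(q/t,\ c_1\psi(t)^{-w_1}(p_1-qx_1),\dots,c_m\psi(t)^{-w_m}(p_m-qx_m)\big),\qquad(q,p)\in\Z^{m+1},
\]
is admissible, and its dual is \eqref{lattice} with $(u,v)=(1/\psi(t),t)$. In both cases the admissible lattice has covolume $(1-F(t))^{-1}$. Let $T$ be the power of $2$ with $u\in[T,2T)$. Then $v\asymp T$ and $F(t)=o(\eps)$.

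Lemma~\ref{stab} provides a basis matrix $G$ of \eqref{lattice}. Its rows come from the rows of an integer matrix $K=(k_{ab})_{0\le a,b\le m}$, and $\det K=1$ because $\det G>0$. We have
\begin{equation}\label{diagonal}
k_{ii}=c_iu^{w_i}\big(1+O(F(t))\big)\qquad(1\le i\le m).
\end{equation}
Thus $(k_{11},\dots,k_{mm})\in\RR_\sigma(T)$. If $h(\sigma)=-\infty$, this is impossible for large $T$, and the set is empty. Assume from now on that $h(\sigma)\ge0$.

Let $K'$ be $K$ with column $0$ deleted. Let $\mathcal K(T)$ be the set of all matrices $K'$ which arise in this way for a given $T$. Put $Z_i=A_1Y_i$, where the constant $A_1$ is so large that always $|k_{ai}|\le Z_i$ and $c_iu^{w_i}\le Z_i$. To $K'$ we attach the graph on $\{0,\dots,m\}$ in which, for $i\ge1$ and $a\ne i$, the edge $a\to i$ has weight $|k_{ai}|/Z_i\le\min\{1,|g_{ai}|\}$. Its cycles have weight at most $\eps$. Let $\pi_i$ be the largest weight of a path from $0$ to $i$, put $\pi_0=1$, and set
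\[
W(K')=\prod_{i=1}^m\frac1{\max\{\eps,\pi_i\}}.
\]

All the $\pi_i$ are positive. Otherwise $J=\{i:\pi_i=0\}$ is non-empty, and $k_{ai}=0$ whenever $a\notin J$ and $i\in J$. The principal minor of $K$ on $J$ then divides $\det K=1$. But by Lemma~\ref{stab} this minor is $\asymp\prod_{i\in J}Y_i$.

\begin{lemma}\label{boxes}
The points $x\in\T^m$ which give rise to a fixed $K'\in\mathcal K(T)$ are covered by $O(W(K'))$ boxes with sides $\eps/(TY_1),\dots,\eps/(TY_m)$.
\end{lemma}

\begin{proof}
Two completions of $K'$ to a matrix of determinant $1$ differ by adding to column $0$ an integer combination of the other columns. This amounts to translating $x$ by an integer vector, so we may fix $K$. Closing a heaviest path from $0$ to $i$ to a cycle of $G$ gives $\pi_i|g_{i0}|\le\eps$. Also $|g_{i0}|\ll1$. Hence
\[
\Big|k_{i0}+\sum_{j=1}^mk_{ij}x_j\Big|\ll\frac{\eps}{T\max\{\eps,\pi_i\}}\qquad(1\le i\le m).
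\]
The vector of these $m$ affine forms therefore lies in one of $O(W(K'))$ cubes of side $\eps/T$. The matrix $(k_{ij}/Y_j)_{1\le i,j\le m}$ has bounded entries and determinant $\asymp1$, so its inverse is bounded. The lemma follows.
\end{proof}

\begin{lemma}\label{count}
We have $\sum_{K'\in\mathcal K(T)}W(K')\lessapprox T^\nu$.
\end{lemma}

\begin{proof}
Write $k^*=\max\{1,|k|\}$. For distinct $i,j\ge1$ put
\[
M_{ij}=\max\{Z_i,Z_j,\eps Z_iZ_j\},\qquad\lambda_{ij}=k_{ij}^*k_{ji}^*/M_{ij}.
\]
The bound on cycles of length two gives $\lambda_{ij}\le1$. Since all edges have weight at most $1$, there is a spanning tree rooted at $0$ in which the path to each $i$ has weight $\pi_i$. Fix $i\ge1$, and let $0=i_0\to i_1\to\dots\to i_r=i$ be this path. We claim that
\begin{equation}\label{path}
k_{0i}^*\prod_{l=1}^{r-1}\lambda_{ii_l}\le Z_i\max\{\eps,\pi_i\}.
\end{equation}

If $k_{0i}\ne0$, then $k_{0i}^*\le Z_i\pi_i$ and the claim holds. So let $k_{0i}=0$. If $k_{ii_l}k_{i_li}\ne0$ for some $1\le l<r$, then $\lambda_{ii_l}\le\eps Z_i$ and the claim holds again. Suppose that there is no such $l$. Let $n$ be the least index with $k_{i_ni}\ne0$, so that $1\le n<r$ and $k_{ii_n}=0$. The edges of the tree correspond to non-zero integers, whence $1/Z_{i_l}\le\pi_{i_l}/\pi_{i_{l-1}}$. Since $\pi_{i_n}|k_{i_ni}|/Z_i\le\pi_i$, we get
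\[
\lambda_{ii_n}\le\frac{|k_{i_ni}|}{Z_{i_n}}\le\frac{Z_i\pi_i}{\pi_{i_{n-1}}}.
\]
For $1\le l<n$ we have $k_{i_li}=0$, and so
\[
\lambda_{ii_l}\le\frac{k_{ii_l}^*}{Z_{i_l}}\le
\begin{cases}\pi_{i_l}/\pi_{i_{l-1}}&\text{if }k_{ii_l}=0,\\
\eps\pi_{i_l}/\pi_i&\text{if }k_{ii_l}\ne0.\end{cases}
\]
The second case comes from the cycle $i_l\to i_{l+1}\to\dots\to i\to i_l$. If it never occurs, the bounds for $1\le l\le n$ multiply to $Z_i\pi_i$. Otherwise, let $l_0<n$ be the last index at which it occurs. Then the bounds for $l_0\le l\le n$ multiply to $\eps Z_i$. The remaining factors are at most $1$, which proves \eqref{path}.

Multiply \eqref{path} over $i$. Each unordered pair $\{i,j\}$ occurs at most once, and $\lambda_{ij}\le1$ for the pairs which do not occur. Therefore
\[
W(K')\le\prod_iZ_i\prod_{i<j}M_{ij}\prod_{i\ge1}\prod_{a\ne i}\frac1{k_{ai}^*}.
\]
The sum of the last double product over the off-diagonal entries is $O((\log T)^{m^2})$. The diagonal has at most $\#\RR_\sigma(T)\lessapprox T^{h(\sigma)}$ values. Finally, $M_{ij}\asymp T^{w_j+(w_i-\sigma)_+}$ for $i<j$. These exponents add up to $\nu$.
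\end{proof}

Fix $j$. Each box in Lemma~\ref{boxes} is covered by $O(\prod_{i<j}Y_j/Y_i)$ cubes of side $T^{-1-\sigma-w_j}$. By Lemma~\ref{count}, the sum of the $s$th powers of the sides of all cubes at level $T$ is
\[
\lessapprox T^{\nu+\sum_{i<j}(w_j-w_i)-s(1+\sigma+w_j)}.
\]
Every point of $\EE(\psi)\cup\EE^*(\psi)$ is covered at infinitely many dyadic levels $T$. If $s>D(\sigma,h(\sigma))$, the exponent is negative for a suitable $j$, so the $s$-dimensional Hausdorff measure vanishes. This proves Theorem~\ref{onesided}(i).

\subsection{Lower bound}
Assume now that $F(t)\to0$, $t^\sigma F(t)\to\infty$ and $h(\sigma)\ge0$. Let $T\to\infty$ along a sequence on which $\#\RR_\sigma(T)=T^{h(\sigma)+o(1)}$.

Put $\Delta_u=\diag(c_1u^{w_1},\dots,c_mu^{w_m})$. Call an integer $m\times m$ matrix $C$ \emph{almost triangular} if, for some $u\in[T,2T]$,
\[
C\Delta_u^{-1}=U+O(\eps),
\]
where $U$ is upper unipotent with entries $O(1)$. Every non-zero vector of $U^{-1}\Z^m$ or of $\Z^mU$ has a non-zero integer coordinate. Since $U+O(\eps)=U(I+O(\eps))$, it follows that
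\begin{equation}\label{separation}
\det C=u(1+O(\eps)),\qquad|\Delta_uz|\ge1-O(\eps),\qquad|k\Delta_u^{-1}|\ge1-O(\eps)
\end{equation}
for all non-zero $z\in C^{-1}\Z^m$ and $k\in\Z^mC$.

\begin{lemma}\label{sufficient}
Let $C$ be almost triangular, let $y\in\R^m$ represent a generator of $\Gamma(C)$, and let $|x-y|_Y\ll\eps/T$. If $T$ is large, then each of the systems \eqref{S} and \eqref{L} has no solution for some $t\asymp T$.
\end{lemma}

\begin{proof}
Let $A$ be a large constant. Since $\psi$ is continuous and $t\psi(t)\to1$, there is $t\in[T/2,4T]$ with $1/\psi(t)=u(1+A\eps)$. As $F(t)/\eps\to\infty$, we have $t=(1-F(t))u(1+A\eps)\le\det C$. So for $0<q<t$ and $p\in\Z^m$, the vector $qy-p$ is a non-zero element of $C^{-1}\Z^m$. By \eqref{separation},
\[
|\Delta_u(qx-p)|\ge1-O(\eps)\ge(1+A\eps)^{-w_1}.
\]
Thus \eqref{S} has no solution.

For \eqref{L} take $t=u(1-A\eps)$. A non-zero $k$ with $|k_i|<c_it^{w_i}$ does not lie in $\Z^mC$, by \eqref{separation}. Since $y$ is a generator, $\|k\cdot y\|\ge1/\det C$. Hence $\|k\cdot x\|\ge(1-O(\eps))/u\ge(1-F(t))/t=\psi(t)$.
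\end{proof}

Let $\CC$ be the set of integer matrices $C=(k_{ai})_{1\le a,i\le m}$ with
\[
(k_{11},\dots,k_{mm})\in\RR_\sigma(T),\qquad|k_{ai}|\le Y_i\ \ (a<i),\qquad|k_{ai}|\le\eps Y_i\ \ (a>i).
\]
These matrices are almost triangular, their principal minors are non-zero, and
\begin{equation}\label{N}
N:=T\,\#\CC\asymp T\,\#\RR_\sigma(T)\prod_iY_i^{i-1}(1+\eps Y_i)^{m-i}=T^{\nu+o(1)}.
\end{equation}
Let $\CC^*$ consist of those $C\in\CC$ for which $\Gamma(C)$ is cyclic.

\begin{lemma}\label{cyclic}
We have $\#\CC\lessapprox\#\CC^*$.
\end{lemma}

\begin{proof}
We may assume that $m\ge2$. By the Smith normal form, $\Gamma(C)$ is cyclic if the minors of order $m-1$ have greatest common divisor $1$. Fix the entries on and below the diagonal. The minors are then polynomials in the remaining entries, of degree at most one in each. The list of all their coefficients has greatest common divisor $1$, because $k_{12}k_{23}\cdots k_{m-1,m}$ occurs in one of them with coefficient $1$.

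We assign values to the variables one at a time, keeping this property. When $k_{ai}$ is assigned, the new coefficients are $\alpha_l+\beta_lk_{ai}$, where $\alpha_l,\beta_l$ are the old ones. So each prime divides all the new coefficients for at most one residue class of $k_{ai}$. The principal minor omitting row and column $a$ does not involve $k_{ai}$, and it does not vanish on $\CC$. It therefore has a non-zero coefficient, of absolute value $H\le T^{O(1)}$, and only the primes dividing $H$ matter. By inclusion--exclusion, the number of permitted values of $k_{ai}$ is at least
\[
Y_i\varphi(H)/H-\#\{\text{divisors of }H\}\ge Y_iT^{-o(1)}.
\]
Multiplying over the variables proves the lemma.
\end{proof}

\subsection{Mass distribution}
Put $\eta_0=\eps/T$. Choose $C\in\CC^*$ uniformly, and then a uniform generator $y$ of $\Gamma(C)$. By Lemma~\ref{cyclic}, each pair $(C,y)$ has probability $\lessapprox1/N$. Let $z$ be an independent random vector with $|z|_Y\le\eta_0$ and with a continuous density which is $O(T\eta_0^{-m})$. Let $\mu_0$ be the law of $y+z$ on $\T^m$.

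We discard a small part of $\mu_0$. Let $\mathcal S_1$ be the set of first rows of the matrices in $\CC$. For $a\ge2$ let
\[
\mathcal S_a=\{k\in\Z^m:\ |k_i|\le A_2\eps Y_i\text{ for }i\le a,\quad|k_i|\le2Y_i\text{ for }i>a\}.
\]
The constant $A_2$ is chosen so that, if two matrices in $\CC$ have the same first row, their $a$th rows differ by an element of $\mathcal S_a$. This is possible by the remarks before \eqref{fibre}. Put $B_a=\#\mathcal S_a$. By \eqref{fibre},
\begin{equation}\label{B}
1\le B_a\ll T,\qquad B_1\cdots B_m\ll\#\CC=N/T.
\end{equation}

Let $n_a(y,\eta)=\#\{k\in\mathcal S_a:\|k\cdot y\|\le\eta\}$. By \eqref{separation}, the set $\mathcal S_a$ contains $O(1)$ points of $\Z^mC$. Applying Lemma~\ref{generator} to its other points gives
\[
\mathbb E\,n_a(y,\eta)\ll(1+\eta B_a)\log\log T.
\]
Call $y$ \emph{good} if $n_a(y,\eta)\le(\log T)^3(1+\eta B_a)$ for all $a$ and all $\eta=2^{-l}\in[\eta_0,1]$. By Markov's inequality, $y$ is good with probability $1-o(1)$. For good $y$,
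\begin{equation}\label{good}
n_a(y,\eta)\lessapprox1+\eta B_a\qquad\text{for all }\eta\ge\eta_0.
\end{equation}
Let $\mu\le\mu_0$ be the part of $\mu_0$ contributed by good $y$. It has a continuous density and mass $1-o(1)$.

\subsection{H\"older exponent for weighted boxes}
Put $s=D(\sigma,h(\sigma))$. Since $\#\CC\ll T^m$, we have $\nu\le m+1$. The term $j=m$ in the definition of $D$ then shows that $0<s<m$. With $j=\lceil s\rceil$, put
\[
\Phi=Y_1\cdots Y_{j-1}Y_j^{s-j+1}.
\]
By the definition of $D$ and by \eqref{N},
\begin{equation}\label{Phi}
\Phi\le T,\qquad\Phi\,\eta_0^{-s}=T^{s(1+\sigma+w_j)-\sum_{i<j}(w_j-w_i)}\le T^\nu\lessapprox N.
\end{equation}
In the next lemma we regard $\mu$ as a periodic measure on $\R^m$.

\begin{lemma}\label{holderbox}
For every $x\in\supp\mu$,
\[
\mu\{x':|x'-x|_Y\le\eta\}\lessapprox
\begin{cases}
(\eta/\eta_0)^{m-s}\,\eta^s/\Phi&\text{if }\eta\le\eta_0,\\
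\eta^s/\Phi&\text{if }\eta_0\le\eta\le1,\\
\eta^m/T&\text{if }\eta\ge1.
\end{cases}
\]
\end{lemma}

\begin{proof}
Let $\eta\ge1$. By \eqref{separation}, each lattice $C^{-1}\Z^m$ has $O(\eta^m)$ points within $|\cdot|_Y$-distance $2\eta$ of $x$. Given $C$, each of them has probability $\lessapprox1/T$. This gives the third bound.

Let $\eta_0\le\eta\le1$, and take a good $y$ with $|x-y|_Y\le\eta_0$. We count the pairs $C'\in\CC^*$, $y'\in C'^{-1}\Z^m$ with $|y'-y|_Y\le3\eta$. Every row $k$ of $C'$ satisfies $k\cdot y'\in\Z$, and so $\|k\cdot y\|\ll\eta$. By \eqref{good}, there are $\lessapprox1+\eta B_1$ choices for the first row. Given the first row, taking differences shows that there are $\lessapprox1+\eta B_a$ choices for row $a$. Given $C'$, there are $O(1)$ choices for $y'$. So the measure in question is
\[
\lessapprox N^{-1}\prod_a(1+\eta B_a).
\]
The function $\eta^{-s}N^{-1}\prod_a(1+\eta B_a)$ is a positive combination of powers of $\eta$. On $[\eta_0,1]$ it is therefore at most the sum of its values at the endpoints. By \eqref{B} and \eqref{Phi}, this sum is $\ll\eta_0^{-s}/N+1/T\lessapprox1/\Phi$. This gives the second bound.

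If $\eta\le\eta_0$, the same count at $\eta_0$ shows that $\lessapprox1$ pairs contribute. By the bound on the density of $z$, each contributes $\lessapprox N^{-1}(\eta/\eta_0)^m$. The first bound now follows from \eqref{Phi}.
\end{proof}

\subsection{H\"older exponent for a general ball}
To pass from weighted boxes to balls we use a discrete version of Falconer's transversality argument for self-affine sets \cite{Falconer88}. Let $V=(v_{ab})$ be chosen uniformly among the upper unipotent integer matrices with
\[
|v_{ab}|\le\frac{Y_b}{2mY_a}\qquad(a<b).
\]
Such a matrix is an automorphism of $\T^m$, and
\begin{equation}\label{shear}
|V\xi-\xi|_Y\le\tfrac12|\xi|_Y\qquad(\xi\in\R^m).
\end{equation}
The matrix $\Delta_uV\Delta_u^{-1}$ is upper unipotent with bounded entries. Hence $CV^{-1}$ is almost triangular for every $C\in\CC$. Moreover, $V$ maps the generators of $\Gamma(C)$ onto those of $\Gamma(CV^{-1})$. So Lemma~\ref{sufficient} applies to every point in the support of the image measure $V\mu$.

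\begin{lemma}\label{transversal}
Let $\xi\in\R^m$, $\eta=|\xi|_Y>0$ and $\rho>0$. Then
\[
\mathbb P(|V\xi|\le\rho)\ll\prod_a\min\{1,\rho Y_a/\eta\}\le\min\{(\rho/\eta)^s\Phi,\ (\rho/\eta)^mT\},
\]
and the probability is zero if $\eta>2\rho Y_m$.
\end{lemma}

\begin{proof}
Choose $b$ with $Y_b|\xi_b|=\eta$. By \eqref{shear}, $|(V\xi)_b|\ge|\xi_b|/2$. So the event is empty unless $|\xi_b|\le2\rho$, which we now assume. Then the factors with $a\ge b$ are at least $1/2$. Let $a<b$ and fix the other entries of row $a$. At most $1+2\rho/|\xi_b|\le4\rho Y_b/\eta$ values of $v_{ab}$ give $|(V\xi)_a|\le\rho$, out of $\gg Y_b/Y_a$ possible values. The rows of $V$ are independent, and the first inequality follows. The second is immediate from the definition of $\Phi$.
\end{proof}

For $0<\rho\le1$ put $E_V(\rho)=(V\mu\times V\mu)\{(x,x'):\operatorname{dist}(x,x')\le\rho\}$. We have $\operatorname{dist}(Vx,Vx')\le\rho$ exactly when $|V\xi|\le\rho$ for some $\xi\in x'-x+\Z^m$. Split according to $\eta/2<|\xi|_Y\le\eta$, where $\eta\le4Y_m$ is a power of $2$, and apply Lemmas~\ref{holderbox} and~\ref{transversal}. Each of the $O(\log T)$ values $\eta\ge\eta_0$ contributes $\lessapprox\rho^s$ to the expectation of $E_V(\rho)$. The values $\eta<\eta_0$ contribute a geometric series with sum $\lessapprox\rho^s$. Therefore
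\begin{equation}\label{small}
\mathbb E\,E_V(\rho)\lessapprox\rho^s\qquad(0<\rho\le1).
\end{equation}

For large balls we need a bound without the factor $T^{o(1)}$. Fix $V$, and let $k\in\Z^m$ with $0<|k|\le Y_1^{1/2}$. If $n\ge1$ and $nk\in\Z^mCV^{-1}$, then $n\gg Y_1^{1/2}$ by \eqref{separation}. As $\varphi(n)\gg n^{1/2}$, Lemma~\ref{generator} gives
\begin{equation}\label{coefficients}
|\widehat{V\mu_0}(k)|\ll Y_1^{-1/4}\qquad(0<|k|\le Y_1^{1/2}).
\end{equation}
Put $\rho_0=Y_1^{-1/(4m)}$. Majorising a ball by a Fej\'er kernel, we get for $\rho_0\le\rho\le1$ that
\begin{equation}\label{large}
E_V(\rho)\le\sup_xV\mu_0(B(x,\rho))\ll\rho^m\sum_{|k|\le1/\rho}|\widehat{V\mu_0}(k)|\ll\rho^m+Y_1^{-1/4}\ll\rho^m.
\end{equation}

\subsection{Conclusion}
Let $0<s'<s$. Summing over $\rho=2^{-l}$ and using \eqref{small} and \eqref{large}, we obtain
\[
\mathbb E\,I_{s'}(V\mu)\ll\sum_{\rho_0\le\rho\le1}\rho^{m-s'}+T^{o(1)}\sum_{\rho<\rho_0}\rho^{s-s'}\ll_{s'}1,
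\]
because $\rho_0$ is a fixed negative power of $T$. So for each $T$ in our sequence we can choose $V$ with $I_{s'}(V\mu)\ll_{s'}1$. These measures have continuous densities. By \eqref{coefficients}, and since $\mu_0-\mu$ has mass $o(1)$, they converge weakly to Lebesgue measure. By Lemma~\ref{sufficient}, a point which lies in infinitely many of their supports belongs to $\EE(\psi)\cap\EE^*(\psi)$. Lemma~\ref{energy} shows that this set has dimension at least $s'$. Letting $s'\to s$ proves Theorem~\ref{onesided}(ii).

Finally, suppose that \eqref{tau} holds. Then part (i) of Theorem~\ref{onesided} applies for every $\sigma<\tau$, and part (ii) applies for every $\sigma>\tau$. Since $D$ is continuous, Theorem~\ref{main} follows on letting $\sigma\to\tau$ from each side. \qed

\section{Hausdorff dimension for typical weights and boxes}\label{typicalsec}

In this section we prove Theorem~\ref{typical}. For $2\le i\le m$ put
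\[
\alpha_i=w_i/w_1\ge1,\qquad\theta_i=c_ic_1^{-\alpha_i},\qquad\beta_i=(\sigma-w_i)_+/w_1,\qquad\beta=\beta_2+\dots+\beta_m.
\]
Thus $\beta<1$ if $\sigma<\tau^*$, and $\beta>1$ if $\sigma>\tau^*$. Let $M_\sigma(X)$ be the number of integers $n\in[X,2X]$ with
\begin{equation}\label{fractional}
\|\theta_in^{\alpha_i}\|\le n^{-\beta_i}\qquad(2\le i\le m),
\end{equation}
and let $\gamma(\sigma)=\limsup_{X\to\infty}\log M_\sigma(X)/\log X$. It makes no difference if $X$ is restricted to powers of $2$.

Every $n\in\mathcal P_\sigma(T)$ satisfies $n\asymp T^{w_1}$ and $\|\theta_in^{\alpha_i}\|\ll T^{w_i-\sigma}$. For large $T$ it therefore satisfies \eqref{fractional} with any fixed smaller value of $\sigma$. Conversely, let $n$ be large and satisfy \eqref{fractional} with a fixed larger value of $\sigma$. Then $n\in\mathcal P_\sigma(T)$ whenever $u=(n/c_1)^{1/w_1}$ lies in $[T,2T]$. By \eqref{fibre}, at every point of continuity of $\gamma$ the function $h$ is continuous and
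\begin{equation}\label{hgamma}
h(\sigma)=w_1\gamma(\sigma)+\sum_{i\ge2}(w_i-\sigma)_+.
\end{equation}
If $\gamma(\sigma)=1-\beta$, the right-hand side is $1-(m-1)\sigma$. By Theorem~\ref{main}, it remains to compute $\gamma$.

\subsection{Case $\tau<w_2$}
For $\sigma<w_2$ we have $\beta=0$, and every $n$ satisfies \eqref{fractional}. So $\gamma(\sigma)=1$, which proves (i).

\subsection{Almost every box}
For fixed $\bw$, the map $\bc\mapsto\theta=(\theta_2,\dots,\theta_m)$ is a diffeomorphism onto $(0,\infty)^{m-1}$. Since $\gamma$ is monotonic, it is enough to treat each rational $\sigma$ separately.

The points $\theta$ of a fixed bounded set which satisfy \eqref{fractional} have measure $O(n^{-\beta})$. By the Borel--Cantelli lemma, for almost every $\theta$ we have $\gamma(\sigma)=-\infty$ if $\beta>1$, and $\gamma(\sigma)\le1-\beta$ if $\beta<1$.

For the reverse inequality let $\beta<1$, and let $\delta>0$ satisfy $\beta+m\delta<1$. Put $H_i=X^{\beta_i+\delta}$ and $H=H_2\cdots H_m$. Fix a Schwartz function $\chi\ge0$ with $\int\chi=1$ and $\supp\widehat\chi\subset[-1,1]$. Being analytic, $\chi$ is positive almost everywhere. Let $\mathcal Q$ be the set of primes in $[X,2X]$, and put
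\[
f_i(y)=\sum_{j\in\Z}H_i\chi(H_i(y+j))=\sum_{|l|\le H_i}\widehat\chi(l/H_i)e(ly),\qquad
\Sigma(\theta)=\sum_{n\in\mathcal Q}\prod_{i\ge2}f_i(\theta_in^{\alpha_i}).
\]
Expanding the square shows that $\int|\Sigma(\theta)-\#\mathcal Q|^2\prod_i\chi(\theta_i)\,d\theta$ is at most the number of solutions of
\[
|l_in^{\alpha_i}-l_i'n'^{\alpha_i}|\le1,\qquad|l_i|,|l_i'|\le H_i\qquad(2\le i\le m)
\]
in $n,n'\in\mathcal Q$ and non-zero integer vectors $l,l'$. Here $n,n',l_i$ determine $l_i'$. So there are $O(XH)$ solutions with $n=n'$.

If $n\ne n'$, choose $i$ with $l_i\ne0$. Then $l_i'\asymp l_i$, and the pair $(l_i,l_i')$ confines $n/n'$ to an interval of length $O(1/(|l_i|X))$. Ratios of distinct primes from $\mathcal Q$ are $(2X)^{-2}$-separated, so this leaves $O(X/|l_i|)$ pairs $(n,n')$. Summing over $l_i,l_i'$ gives $O(XH_i)$, and the other coordinates have $O(H/H_i)$ values.

The integral is therefore $O(XH)=o((\#\mathcal Q)^2)$. Along a subsequence of $X$ we get $\Sigma(\theta)/\#\mathcal Q\to1$ for almost every $\theta$. Now $f_i\ll H_i$ everywhere, and $f_i(y)\ll X^{-3}$ if $\|y\|>(2X)^{-\beta_i}$. Hence $M_\sigma(X)\gg\#\mathcal Q/H$ along this subsequence. Letting $\delta\to0$ gives $\gamma(\sigma)\ge1-\beta$ almost everywhere, which proves (ii).

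\subsection{Almost all weights}
Fix $\bc$, and parametrise the weights by $(\alpha_2,\dots,\alpha_m)\in[1,\infty)^{m-1}$. We have $\theta_in^{\alpha_i}=c_i(n/c_1)^{\alpha_i}$. For large $n$, the substitution $y=c_i(n/c_1)^{\alpha_i}$ shows that the $\alpha_i$ in a fixed bounded interval with $\|y\|\le\eta$ have measure $O(\eta)$. Let $\beta_2',\dots,\beta_m'\ge0$ be rational numbers with sum greater than $1$. By the Borel--Cantelli lemma, for almost all weights only finitely many $n$ satisfy $\|\theta_in^{\alpha_i}\|\le n^{-\beta_i'}$ for all $i$. If $\sigma>\tau^*$, we can choose such numbers with $\beta_i'\le\beta_i$. So $\gamma(\sigma)=-\infty$, which proves (iii). \qed

\section{Proofs of the propositions}\label{props}

\subsection{Proof of Proposition~\ref{rational}}
Let $\sigma>a_1a_m/b$ and $(P_1,\dots,P_m)\in\RR_\sigma(T)$. The integers $P_1^{a_i}$ and $P_i^{a_1}$ both equal $u^{a_1a_i/b}(1+O(T^{-\sigma}))$, so they coincide when $T$ is large. Thus $P_i=r^{a_i}$ for all $i$, where $r=P_1^{1/a_1}$. Since the $a_i$ have greatest common divisor $1$, the number $r$ is rational, and hence an integer of size $\asymp T^{1/b}$. Conversely, each positive integer $r$ with $r^b\in[T,2T]$ gives a point of $\RR_\sigma(T)$. So $h(\sigma)=1/b$, and Theorem~\ref{main} gives the first statement.

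If $a_1=1$, then $\theta_in^{\alpha_i}=n^{a_i}$ is always an integer. So $\gamma\equiv1$, and the second statement follows from \eqref{hgamma}. \qed

\subsection{Proof of Proposition~\ref{rectangle}}
Put $\theta=c_2/c_1$. For $\sigma\le1/2$ we have $\gamma(\sigma)=1$. For $\sigma\ge1/2$, condition \eqref{fractional} says that $|\theta-p/n|\le n^{-2\sigma}$ for some integer $p$. So $\gamma(\sigma)=-\infty$ if $\sigma>\omega/2$. We claim that
\begin{equation}\label{gammarect}
\gamma(\sigma)=\max\{2-2\sigma,\ 1-2\sigma/\omega\}\qquad(1/2\le\sigma<\omega/2).
\end{equation}

The solutions $(n,p)$ with $n\in[X,2X]$ lie in the parallelogram $|n|\le2X$, $|\theta n-p|\le X^{1-2\sigma}$. If two of them are linearly independent, their number is bounded by a constant times its area, which is $O(X^{2-2\sigma})$. Otherwise they are multiples of one primitive vector $(q,p)$ with $|\theta-p/q|\le X^{-2\sigma}$. Then $q\ge X^{2\sigma/\omega-o(1)}$, and there are at most $X^{1-2\sigma/\omega+o(1)}$ solutions. This proves the upper bound in \eqref{gammarect}.

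If $\sigma<1$, the pigeonhole principle gives $\gg X^{2-2\sigma}$ positive integers $n\le X$ with $\|\theta n\|\le X^{1-2\sigma}$. All of them satisfy \eqref{fractional}, so $\gamma(\sigma)\ge2-2\sigma$. Next let $2\sigma<\lambda<\omega$. There are fractions $p/q$, not necessarily reduced, with $q$ arbitrarily large and $|\theta-p/q|\le q^{-\lambda}$. Every multiple $n\le q^{\lambda/(2\sigma)}$ of $q$ satisfies \eqref{fractional}. So $\gamma(\sigma)\ge1-2\sigma/\lambda$, and \eqref{gammarect} follows.

Here $D(\tau,h)=\big(h+\frac32+(\frac12-\tau)_+\big)/(\frac32+\tau)$. The proposition follows from \eqref{hgamma} and Theorem~\ref{main}. \qed

\subsection{Proof of Proposition~\ref{boundary}}
Again put $\theta=c_2/c_1$. Suppose that $\EE(\psi_1)$ or $\EE^*(\psi_1)$ is non-empty. Then \eqref{diagonal} gives arbitrarily large integers $P_1,P_2\asymp t^{1/2}$ with
\[
|\theta-P_2/P_1|\ll\frac1{t\log t}=o(P_1^{-2}).
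\]
This is impossible, since $\theta$ is badly approximable.

For $\psi_2$, we have $\omega=2$, and \eqref{gammarect} gives $h(1-)=0$. By Theorem~\ref{main}, $\hdim\EE(\psi_2)\le D(1,0)=3/5$. On the other hand, let $P_2/P_1$ be a convergent of $\theta$, and put $u=(P_1/c_1)^2=\theta P_1^2$. Then $P_1=c_1u^{1/2}$ and
\[
\Big|\frac{P_2}{c_2u^{1/2}}-1\Big|=\frac1\theta\Big|\frac{P_2}{P_1}-\theta\Big|\le\frac1u.
\]
So $\RR_1(u)\ne\emptyset$ for arbitrarily large $u$, and $h(1)\ge0$. Theorem~\ref{onesided}(ii) with $\sigma=1$ gives $\hdim\EE(\psi_2)\ge3/5$. \qed

\end{document}
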